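\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{step}{Step}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand\RR{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\HH{\mathbb{H}}
\newcommand\fg{\mathfrak{g}}
\newcommand\sD{\mathscr{D}}
\newcommand\sE{\mathscr{E}}
\newcommand\sH{\mathscr{H}}
\newcommand\sK{\mathscr{K}}
\newcommand\sN{\mathscr{N}}
\newcommand\sP{\mathscr{P}}
\newcommand\sR{\mathscr{R}}
\newcommand\sX{\mathscr{X}}
\newcommand\eps{\varepsilon}
\newcommand\SU{\operatorname{SU}}
\newcommand\SO{\operatorname{SO}}
\newcommand\ad{\operatorname{ad}}
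\newcommand\Ind{\operatorname{Ind}}
\newcommand\tr{\operatorname{tr}}
\newcommand\Real{\operatorname{Re}}
\newcommand\Imag{\operatorname{Im}}

\begin{document}

\title[Morse index and energy of Yang-Mills connections]{Morse index and energy of Yang-Mills connections: A Bernstein theorem on $\RR^4$ and a priori bounds on $S^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a stable Yang-Mills connection over $\RR^4$ with structure group $\SU(2)$ or $\SO(3)$ is self-dual or anti-self-dual, with no hypothesis on its energy or on the growth of its curvature. This removes the finite-energy assumption from the stability theorem of Bourguignon, Lawson, and Simons. More generally, the energy of any other Yang-Mills connection over $\RR^4$ is bounded by a universal function of its Morse index. In particular, the non-minimal Yang-Mills connections over $S^4$ with bounded index have bounded energy.
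\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec:intro}
We show in this article that the Morse index of a non-minimal Yang-Mills connection over four-dimensional Euclidean space, or over the round four-sphere, controls its energy. The case of index zero is a Bernstein theorem: every entire stable solution is an instanton. The energy gap theorems of Min-Oo \cite{MinOo}, Parker \cite{Parker}, and Feehan \cite{Feehan} keep the non-minimal critical points of the Yang-Mills functional away from its absolute minima. Our results give the opposite bound, and keep the critical points of a given index away from infinite energy.

Section \ref{subsec:functional} fixes notation and Section \ref{subsec:earlier} describes earlier work. The results are stated in Section \ref{subsec:main}, and their proofs are sketched in Section \ref{subsec:outline}.

\subsection{The Yang-Mills energy functional and its Morse index}
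\label{subsec:functional}
Throughout, $G$ is $\SU(2)$ or $\SO(3)$, and its Lie algebra $\fg$ carries minus the Killing form. Let $A$ be a smooth connection on a principal $G$-bundle $P$ over an oriented Riemannian four-manifold $X$, with curvature $F=F^++F^-$. Its energy is
\[
\sE(A)=\frac12\int_X|F|^2\in[0,\infty],
\]
and it is \emph{Yang-Mills} if $d_A^*F=0$, or equivalently $d_AF^\pm=0$. We call $A$ an \emph{instanton} if $F^+\equiv0$ or $F^-\equiv0$. A Yang-Mills connection that is not an instanton is \emph{non-minimal}.

The second variation of $\sE$ at $A$ is the conformally invariant form
\begin{equation}
\label{eq:Q}
Q(a,b)=\int_X\langle d_Aa,d_Ab\rangle+\langle F,[a\wedge b]\rangle,\qquad Q(a):=Q(a,a).
\end{equation}
It is defined for smooth $\ad P$-valued one-forms, one of which has compact support. The \emph{Morse index}, $\Ind A$, is the supremum of the dimensions of the spaces of compactly supported forms on which $Q$ is negative definite. We call $A$ \emph{stable} if $\Ind A=0$. Instantons are stable, whether or not their energy is finite.

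\subsection{Isolation, stability, and index of critical points}
\label{subsec:earlier}
Bourguignon, Lawson, and Simons \cite{BL,BLS} proved two theorems about Yang-Mills connections over $S^4$. The first says that instantons are isolated. It was extended to an $L^2$ energy gap for positive metrics in \cite{MinOo,Parker}, and for generic metrics, under topological hypotheses, in \cite{Feehan}. Gursky, Kelleher, and Streets \cite{GKSgap} gave a conformally invariant version with an explicit constant. The second theorem says that a stable $\SU(2)$ connection is an instanton. By Uhlenbeck's removable singularity theorem \cite{UhlRem}, this is a statement about connections of finite energy over $\RR^4$. See Stern \cite{Stern} and Ge and Xiao \cite{GeXiao} for other groups and homogeneous spaces, again with finite energy.

Non-minimal solutions over $S^4$ exist \cite{SSU,SadunSegert}, and a Morse theory for $\sE$, as in Taubes \cite{TauFrame}, has to account for those of each index. Taubes \cite{TauStab} showed that a non-minimal $\SU(2)$ connection over $S^4$ has index at least $2|c_2|+2$. This bounds the topology of the bundle in terms of the index, but gives no control of the energy on a fixed bundle. Gursky, Kelleher, and Streets \cite{GKSindex} bounded the index from above by a linear function of the energy. We know of no earlier bound in the reverse direction, and of no classification of entire stable solutions without a hypothesis at infinity.

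The corresponding results for minimal surfaces in $\RR^3$ are basic tools. Complete two-sided stable ones are planes \cite{dCP,FCS}, and finite index is equivalent to finite total curvature \cite{FC}. The closer analogue for us is Micallef's theorem \cite{Micallef} that complete oriented stable minimal surfaces in $\RR^4$ are holomorphic, and that theorem assumes parabolicity. An entire Yang-Mills field can grow arbitrarily fast, so the test forms of Bourguignon and Lawson cannot simply be cut off.

\subsection{Main results}
\label{subsec:main}

\begin{mainthm}[Stable Yang-Mills connections over Euclidean space]
\label{thm:bernstein}
A smooth Yang-Mills connection over $\RR^4$ with structure group $\SU(2)$ or $\SO(3)$ is stable if and only if it is self-dual or anti-self-dual.
\end{mainthm}

\begin{mainthm}[The Morse index controls the energy]
\label{thm:energy}
There is a non-decreasing function $\Theta:\{0,1,2,\ldots\}\to(0,\infty)$ such that every smooth, non-minimal Yang-Mills connection $A$ over $\RR^4$ with structure group $\SU(2)$ or $\SO(3)$ and finite index obeys
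\[
\sE(A)\leq\Theta(\Ind A).
\]
Consequently, a Yang-Mills connection over $\RR^4$ with one of these groups has finite index if and only if it is an instanton or extends to a smooth Yang-Mills connection on a bundle over $S^4$.
\end{mainthm}

Instantons must be excluded from the estimate. Constant self-dual abelian fields, for example, are stable and have infinite energy.

\begin{maincor}[Critical points of bounded index over the four-sphere]
\label{cor:sphere}
Every non-minimal Yang-Mills connection of index at most $n$, on any principal $G$-bundle over the round $S^4$, has energy at most $\Theta(n)$. Along a sequence of non-minimal Yang-Mills connections over $S^4$, the index is bounded if and only if the energy is bounded.
\end{maincor}

Thus Uhlenbeck compactness applies to the set of all non-minimal critical points over $S^4$ of a given index. Theorem \ref{thm:bernstein} can also be used in blow-up arguments where no energy bound is available.

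\begin{maincor}[Stable connections over closed four-manifolds]
\label{cor:closed}
Let $(X,g)$ be a closed, oriented Riemannian four-manifold and let $\eps>0$. There is a constant $C=C(g,\eps)$ such that every stable Yang-Mills connection, on any principal $G$-bundle over $X$, obeys
\[
\min\{|F^+|,|F^-|\}\leq\eps\|F\|_{L^\infty(X)}+C\quad\text{on }X.
\]
\end{maincor}

\begin{rmk}[What is not proved]
The function $\Theta$ comes from a compactness argument and is not explicit. In view of \cite{GKSindex} one may hope that it can be taken linear, but we do not prove this. We do not treat larger structure groups, and over manifolds other than $\RR^4$ and $S^4$ we obtain only Corollary \ref{cor:closed}.
\end{rmk}

\subsection{Outline}
\label{subsec:outline}
Section \ref{sec:identities} writes the second variation in quaternionic form. Averaging it over complex structures is due to Bourguignon and Lawson \cite{BL}, and its use with harmonic spinors is due to Taubes \cite{TauStab}. The new ingredient is Proposition \ref{prop:mixed}. It expresses the first-order Dirac pairing of two spinors of \emph{opposite} chirality as a sum of values of $Q$.

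In Section \ref{sec:index} we deduce that a non-minimal connection of finite index has few approximately harmonic spinors in any ball, and that its energy density obeys a Hardy inequality on all but a few of any family of disjoint regions. No growth hypothesis is needed, because the spinors that obstruct the argument automatically decay just fast enough to be cut off. Unlike non-minimality itself, both conclusions survive passage to blow-up limits.

In Section \ref{sec:liouville} we show that a stable connection with bounded curvature that satisfies these conclusions is flat. The proof uses a cubic curvature estimate, in the spirit of Schoen, Simon, and Yau \cite{SSY}, and a local index computation given in Appendix \ref{app}. This yields an interior curvature estimate. Section \ref{sec:proofs} combines it with a decomposition theorem of Grigor'yan, Netrusov, and Yau \cite{GNY} to prove the main results.

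\section{Quaternionic identities for the second variation}
\label{sec:identities}

\subsection{Notation}
Identify $\RR^4$ with the quaternions $\HH$, with standard basis $e_0=1,e_1,e_2,e_3$, and write $x=\sum x_\mu e_\mu$. Greek indices are summed from $0$ to $3$, and the indices $j,l$ from $1$ to $3$. After trivializing $P$, we identify a one-form with the function $a=\sum a_\mu e_\mu$ taking values in $\HH\otimes\fg$. Conjugation, $\Real$, $\Imag$, and multiplication by quaternions act on the first factor, and brackets with elements of $\fg$ act on the second. We put $\sD=C_c^\infty(\RR^4;\HH\otimes\fg)$ and write $\|\cdot\|$ for the $L^2$ norm.

For $y\in\HH\otimes\fg$ and $q\in\HH$, one checks on basis elements that
\begin{gather}
\label{eq:quat}
\sum e_\alpha y\bar e_\alpha=\sum\bar e_\alpha ye_\alpha=4\Real y,\qquad
\sum e_\alpha ye_\alpha=-2\bar y,\qquad
\sum\Real(e_\alpha y)\bar e_\alpha=y,\\
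\label{eq:casimir}
\sum qe_\alpha\otimes\bar e_\alpha=\sum e_\alpha\otimes\bar e_\alpha q\quad\text{in }\HH\otimes_\RR\HH.
\end{gather}
Since $\HH\otimes_\RR\HH^{\mathrm{op}}\cong\operatorname{End}_\RR\HH$, for $z_j\in\HH\otimes\fg$ we also have
\begin{equation}
\label{eq:indep}
\sum_je_je_\alpha z_j=0\ \text{ for all }\alpha\quad\Longrightarrow\quad z_1=z_2=z_3=0.
\end{equation}

For a two-form $\omega$, set
\[
\pi^+\omega=\sum_{\mu<\nu}\omega_{\mu\nu}e_\nu\bar e_\mu,\qquad
\pi^-\omega=\sum_{\mu<\nu}\omega_{\mu\nu}\bar e_\mu e_\nu .
\]
These are imaginary, with $e_1$-components $\omega_{01}\pm\omega_{23}$, and $\langle\pi^\pm\omega,\pi^\pm\omega'\rangle=2\langle\omega^\pm,\omega'^\pm\rangle$. We write $f^\pm=\pi^\pm F=\sum f_j^\pm e_j$. With $\nabla=\nabla_A$, the two Dirac operators are
\[
D^+\psi=\sum(\nabla_\mu\psi)\bar e_\mu,\qquad D^-\chi=\sum\bar e_\mu\nabla_\mu\chi .
\]
The first commutes with left multiplication by constant quaternions and the second with right multiplication. Integration by parts gives
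\begin{equation}
\label{eq:adjoint}
\int\langle\overline{D^+\psi},\chi\rangle=-\int\langle\bar\psi,D^-\chi\rangle .
\end{equation}
Since $F^-(u,v)=\frac12\langle uf^-,v\rangle$, the Yang-Mills equation $d_A^*F^-=0$ reads $\sum e_\mu\nabla_\mu f^-=0$. Its conjugate is
\begin{equation}
\label{eq:YM}
D^+f^-=0.
\end{equation}
The reflection $x\mapsto\bar x$, combined with conjugation of the fields, interchanges $D^+$ with $D^-$ and $F^+$ with $F^-$.

\subsection{The identities}
In this section $A$ is a Yang-Mills connection over $\RR^4$.

\begin{lem}[Chiral forms of the second variation]
We have
\begin{align}
\label{eq:Qplus}
Q(a,b)&=\int\langle\Imag D^+a,\Imag D^+b\rangle+\sum_j\langle e_j[f_j^+,a],b\rangle\\
\label{eq:Qminus}
&=\int\langle\Imag D^-a,\Imag D^-b\rangle+\sum_j\langle[f_j^-,a]e_j,b\rangle .
\end{align}
\end{lem}

\begin{proof}
Compactly supported variations do not change the Chern-Weil integral, so $\int\langle d_Aa,*d_Ab\rangle+\langle *F,[a\wedge b]\rangle=0$. Adding this to \eqref{eq:Q}, or subtracting it, gives
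\[
Q(a,b)=\int\langle\pi^\pm d_Aa,\pi^\pm d_Ab\rangle+\langle f^\pm,\pi^\pm[a\wedge b]\rangle .
\]
Now $\pi^\pm d_Aa=\Imag D^\pm a$, while
\[
\pi^+[a\wedge b]=\sum_{\mu\neq\nu}[a_\mu,b_\nu]e_\nu\bar e_\mu,\qquad
\pi^-[a\wedge b]=\sum_{\mu\neq\nu}[a_\mu,b_\nu]\bar e_\mu e_\nu .
\]
The formulas follow from the invariance of the inner product on $\fg$.
\end{proof}

\begin{lem}[Averaging over complex structures]
\label{lem:average}
Let $q\equiv1$, or let $q=x-x_0$ for some $x_0\in\HH$. For $\psi,\chi\in\sD$,
\[
\sum_\alpha Q(qe_\alpha\psi)=3\|qD^+\psi\|^2,\qquad
\sum_\alpha Q(\chi e_\alpha q)=3\|qD^-\chi\|^2 .
\]
\end{lem}

\begin{proof}
The term $\sum(\partial_\mu q)e_\alpha\psi\bar e_\mu$ is real by \eqref{eq:quat}, so
\begin{equation}
\label{eq:twistor}
\Imag D^+(qe_\alpha\psi)=\Imag(qe_\alpha D^+\psi).
\end{equation}
For every $\phi$ we have $\sum_\alpha|\Imag(qe_\alpha\phi)|^2=3|q|^2|\phi|^2$. The curvature terms in \eqref{eq:Qplus} sum to zero, because $\sum_\alpha\bar e_\alpha\bar qe_jqe_\alpha=4\Real(\bar qe_jq)=0$. This proves the first identity. The second follows in the same way from \eqref{eq:Qminus}.
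\end{proof}

\begin{prop}[The Dirac pairing as a second variation]
\label{prop:mixed}
For $\psi,\chi\in\sD$,
\begin{equation}
\label{eq:mixed}
\sum_\alpha\Big(Q(xe_\alpha\psi,\chi\bar e_\alpha)-Q(e_\alpha\psi,\chi\bar e_\alpha x)\Big)=-12\int\langle\bar\psi,D^-\chi\rangle .
\end{equation}
\end{prop}

\begin{proof}
Put $\phi=D^+\psi$. Each term has the form $Q(p\psi,\chi p')$ for quaternion-valued functions $p$ and $p'$. By \eqref{eq:twistor}, its integrand in \eqref{eq:Qplus} is
\[
B(p,p')+\Big\langle\Imag(p\phi),\ \chi\sum_\mu(\partial_\mu p')\bar e_\mu\Big\rangle ,
\]
where
\[
B(p,p')=\Big\langle\Imag(p\phi),\sum_\mu(\nabla_\mu\chi)p'\bar e_\mu\Big\rangle+\sum_j\langle e_jp[f_j^+,\psi],\chi p'\rangle
\]
is real bilinear in the pointwise values of $p$ and $p'$. By \eqref{eq:casimir}, the terms $B$ cancel in \eqref{eq:mixed}. The sum $\sum(\partial_\mu p')\bar e_\mu$ vanishes for $p'=\bar e_\alpha$ and equals $4\bar e_\alpha$ for $p'=\bar e_\alpha x$. The left-hand side of \eqref{eq:mixed} is therefore
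\[
-4\int\Big\langle\sum_\alpha\Imag(e_\alpha\phi)e_\alpha,\ \chi\Big\rangle .
\]
By \eqref{eq:quat}, $\sum\Imag(e_\alpha\phi)e_\alpha=-2\bar\phi-\bar\phi=-3\bar\phi$. Now apply \eqref{eq:adjoint}.
\end{proof}

When $\psi$ is a multiple of the curvature, there is a variant in which $\chi$ is multiplied only by constants. It allows us to use many centers $x_0$ at once.

\begin{lem}[An identity for multiples of the curvature]
\label{lem:special}
Let $\varphi\in C_c^\infty(\RR^4;\RR)$, $\omega=\varphi f^-$, and $q=x-x_0$. For $\chi\in\sD$,
\[
\sum_\alpha Q(qe_\alpha\omega,\chi e_\alpha)=-\int\langle4\omega+(D^+\omega)q,\ D^-\chi\rangle .
\]
Moreover, $|D^+\omega|=|d\varphi|\,|f^-|$.
\end{lem}

\begin{proof}
The last assertion follows from \eqref{eq:YM}. For the identity we use \eqref{eq:Qminus}. Its curvature terms sum to
\[
\varphi\sum_{j,l}\Big\langle[f_j^-,f_l^-]\,q\sum_\alpha e_\alpha e_le_j\bar e_\alpha,\ \chi\Big\rangle ,
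\]
which vanishes because $\Real(e_le_j)=-\delta_{lj}$. The remaining terms sum to
\[
\Big\langle\sum_\alpha\big(\Imag D^-(qe_\alpha\omega)\big)\bar e_\alpha,\ D^-\chi\Big\rangle,
\quad\text{with}\quad
D^-(qe_\alpha\omega)=4e_\alpha\omega+\sum_\mu\bar e_\mu qe_\alpha\nabla_\mu\omega .
\]
If $p\in\HH$ and $w$ is imaginary, then \eqref{eq:quat} gives
\[
\sum_\alpha\Imag(pe_\alpha w)\bar e_\alpha=4p\Real w-\sum_\alpha\Real(e_\alpha wp)\bar e_\alpha=-wp.
\]
Apply this with $(p,w)=(4,\omega)$ and with $(p,w)=(\bar e_\mu q,\nabla_\mu\omega)$.
\end{proof}

\section{Morse index and spectral bounds for coupled Dirac operators}
\label{sec:index}

\subsection{Low modes and the Hardy inequality}

\begin{defn}[Number of low modes]
\label{def:N}
Let $A$ be a connection over an open set $\Omega\subset\RR^4$. We let $N(A)$ be the supremum, over all balls $B_r\subset\Omega$ of any radius $r$ and both choices of sign, of the dimensions of the subspaces $V\subset C_c^\infty(B_r;\HH\otimes\fg)$ such that
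\[
r\|D^\pm\psi\|<\|\psi\|\quad\text{for all }\psi\in V\setminus\{0\}.
\]
\end{defn}

\begin{defn}[Tame connection]
A Yang-Mills connection is \emph{tame} on an open set $\Omega\subset\RR^4$ if it is stable on $\Omega$ and
\begin{equation}
\label{eq:hardy}
\int\varphi^2|F|^2\leq\int|x-x_0|^2|d\varphi|^2|F|^2
\quad\text{for all }\varphi\in C_c^\infty(\Omega;\RR)\text{ and }x_0\in\RR^4 .
\end{equation}
\end{defn}

Both notions are invariant under isometries, dilations, and gauge transformations. Stability, tameness, and a bound $N(A)\leq n$ all pass to $C^\infty_{\mathrm{loc}}$ limits, since the failure of each is detected by a strict inequality on a finite-dimensional space of compactly supported functions.

\subsection{The range of the Dirac operator}
The next lemma is where we use that $\fg$ has rank one.

\begin{lem}[Harmonic spinors that commute with $F^+$]
\label{lem:reducible}
Let $A$ be a Yang-Mills connection over $\RR^4$ with $F^+\not\equiv0$. Suppose that $\psi\not\equiv0$ obeys $D^+\psi=0$ and $[f_j^+,\psi]=0$ for all $j$. Then there is a parallel unit section $\xi$ of $\ad P$ such that $\psi=\psi_0\,\xi$, where $\psi_0:\RR^4\to\HH$ is harmonic.
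\end{lem}

\begin{proof}
In local Coulomb gauges, $A$ and $\psi$ are real analytic. So there is a ball on which neither $F^+$ nor $\psi$ vanishes. Commuting elements of $\fg$ are proportional, and hence $F^+=\omega\,\xi$ and $\psi=\psi_0\,\xi$ on that ball, with $|\xi|=1$. The component of $d_AF^+=0$ orthogonal to $\xi$ is $\omega\wedge d_A\xi=0$. A non-zero self-dual two-form is non-degenerate, so $d_A\xi=0$. By analyticity and simple connectivity, $\xi$ extends to a parallel section over $\RR^4$, and $\psi=\psi_0\,\xi$ everywhere. Finally, $\sum(\partial_\mu\psi_0)\bar e_\mu=0$, so $\psi_0$ is harmonic.
\end{proof}

For the rest of this section, $A$ is a non-minimal Yang-Mills connection over $\RR^4$ with $I=\Ind A<\infty$. Choose an $I$-dimensional subspace $\sN\subset\sD$ on which $Q$ is negative definite. Let $\sP$ be the space of smooth one-forms, with arbitrary support, that are $Q$-orthogonal to $\sN$. Then $\sD=\sN\oplus(\sP\cap\sD)$ and $Q\geq0$ on $\sP\cap\sD$. In particular,
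\begin{equation}
\label{eq:CS}
\Big|\sum_\alpha Q(a_\alpha,b_\alpha)\Big|^2\leq\sum_\alpha Q(a_\alpha)\sum_\alpha Q(b_\alpha)
\quad\text{for }a_\alpha,b_\alpha\in\sP\cap\sD .
\end{equation}
Let $\sH$ be the Hilbert space with norm $\|\phi\|_\sH^2=\int(1+|x|^2)|\phi|^2$, and put
\[
\sX=\{\chi\in\sD:\ \chi e_\alpha\in\sP\text{ and }\chi e_\alpha x\in\sP\text{ for all }\alpha\}.
\]

\begin{lem}[The range has bounded codimension]
\label{lem:range}
The closure $\sR$ of $D^-\sX$ in $\sH$ has codimension at most $12I$.
\end{lem}

\begin{proof}
The space $\sX$ has codimension at most $8I$ in $\sD$. By \eqref{eq:adjoint} and elliptic regularity, the annihilator of $D^-\sD$ in the dual of $\sH$ is identified by conjugation with
\[
\sK=\Big\{\psi\in C^\infty:\ D^+\psi=0,\ \int(1+|x|^2)^{-1}|\psi|^2<\infty\Big\}.
\]
So it suffices to show that $\dim\sK\leq4I$. If not, there is a non-zero $\psi\in\sK$ with $e_\alpha\psi\in\sP$ for all $\alpha$.

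Let $\beta_R$ be a cutoff function equal to $1$ on $B_R(0)$ and supported in $B_{2R}(0)$, with $|d\beta_R|\leq2/R$. For large $R$ we have $e_\alpha\beta_R\psi\in\sP\cap\sD$. By Lemma \ref{lem:average},
\[
0\leq Q(e_\alpha\beta_R\psi)\leq3\|D^+(\beta_R\psi)\|^2\leq\frac{12}{R^2}\int_{R\leq|x|\leq2R}|\psi|^2\longrightarrow0 .
\]
The Cauchy-Schwarz inequality now gives $Q(e_\alpha\psi,b)=0$ for $b\in\sP\cap\sD$. The same holds for $b\in\sN$, and hence for all $b\in\sD$. Since $D^+(e_\alpha\psi)=0$, formula \eqref{eq:Qplus} shows that $\sum_je_je_\alpha[f_j^+,\psi]=0$ for all $\alpha$. Thus $[f_j^+,\psi]=0$ by \eqref{eq:indep}.

By Lemma \ref{lem:reducible}, $\psi=\psi_0\,\xi$ with $\psi_0$ harmonic. Since $\int_{B_R(0)}|\psi_0|^2=O(R^2)$, the mean value inequality gives $\psi_0=0$, a contradiction.
\end{proof}

\subsection{Bounds in terms of the index}

\begin{prop}[The index bounds the number of low modes]
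\label{prop:N}
We have $N(A)\leq20I$.
\end{prop}

\begin{proof}
Suppose that a space $V$ as in Definition \ref{def:N} has dimension greater than $20I$. After a translation, a dilation, and possibly a reflection, we may assume that the ball is $B_1(0)$ and the operator is $D^+$. We define $\sP$, $\sX$, and $\sR$ after this normalization. By Lemma \ref{lem:range}, there is a non-zero $\psi\in V$ with
\[
e_\alpha\psi\in\sP\ \text{ and }\ xe_\alpha\psi\in\sP\ \text{ for all }\alpha,\qquad\bar\psi\in\sR,
\]
as these are at most $8I+12I$ linear conditions. For $\chi\in\sX$, Proposition \ref{prop:mixed}, inequality \eqref{eq:CS}, and Lemma \ref{lem:average} give
\begin{equation}
\label{eq:dirac}
\begin{aligned}
12\Big|\int\langle\bar\psi,D^-\chi\rangle\Big|
&\leq3\|xD^+\psi\|\,\|D^-\chi\|+3\|D^+\psi\|\,\|xD^-\chi\|\\
&\leq3\|D^+\psi\|_\sH\|D^-\chi\|_\sH .
\end{aligned}
\end{equation}
Let $D^-\chi\to\bar\psi$ in $\sH$. Since $1+|x|^2\leq2$ on the support of $\psi$, we obtain $12\|\psi\|^2\leq6\|D^+\psi\|\,\|\psi\|$. This contradicts $\|D^+\psi\|<\|\psi\|$.
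\end{proof}

\begin{rmk}[A check on the constants]
For the product connection, \eqref{eq:dirac} is the stereographic form of the fact that the eigenvalues of the Dirac operator on the unit four-sphere have modulus at least $2$. That bound is attained.
\end{rmk}

\begin{prop}[The index bounds the number of regions that are not tame]
\label{prop:tame}
In any family of disjoint open subsets of $\RR^4$, there are at most $33I$ on which $A$ is not tame.
\end{prop}

\begin{proof}
Forms with disjoint supports are $Q$-orthogonal, so $A$ is unstable on at most $I$ of the sets. Suppose that \eqref{eq:hardy} fails on more than $32I$ of them. On each such set it fails with $F$ replaced by one of $f^+$ and $f^-$. After a reflection, we may assume that it fails for $f^-$ on more than $16I$ sets. By the last assertion of Lemma \ref{lem:special}, we obtain more than $16I$ functions $\omega_m=\varphi_mf^-$ with disjoint compact supports, and functions $q_m=x-x_m$, such that
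\[
\|q_mD^+\omega_m\|<\|\omega_m\|=1 .
\]
For a non-zero real vector $c=(c_m)$, put
\[
a_\alpha=\sum_mc_mq_me_\alpha\omega_m,\qquad
w=\sum_mc_m\big(4\omega_m+(D^+\omega_m)q_m\big).
\]
Since the supports are disjoint, $\|w\|>3|c|$ and, by Lemma \ref{lem:average}, $\sum Q(a_\alpha)<3|c|^2$. Choose $c\neq0$ so that all $a_\alpha\in\sP$ and $w\in\sR$; these are at most $4I+12I$ linear conditions. For $\chi\in\sX$, Lemma \ref{lem:special}, inequality \eqref{eq:CS}, and Lemma \ref{lem:average} give
\[
\Big|\int\langle w,D^-\chi\rangle\Big|=\Big|\sum_\alpha Q(a_\alpha,\chi e_\alpha)\Big|\leq3|c|\,\|D^-\chi\| .
\]
Letting $D^-\chi\to w$ yields $\|w\|\leq3|c|$, a contradiction.
\end{proof}

\section{A Liouville theorem and curvature estimates for tame connections}
\label{sec:liouville}
We use the following standard consequences of Uhlenbeck's theorems \cite{UhlLp,UhlRem}; see also \cite[Sections 2.3 and 4.4]{DK}. If $A$ is Yang-Mills and $|F|\leq4r^{-2}$ on a ball $B_{2r}$, then $|\nabla^kF|\leq C_kr^{-2-k}$ on $B_r$. A sequence of Yang-Mills connections with locally uniformly bounded curvature, on balls that exhaust $\RR^4$, has a subsequence that converges in $C^\infty_{\mathrm{loc}}$ modulo gauge transformations. The same is true if the metrics vary and converge smoothly to the Euclidean metric. Balls $B_R$ with no specified center are centered at the origin.

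\subsection{Limits with commuting curvatures}

\begin{lem}[A stable connection has a limit whose chiral curvatures commute]
\label{lem:limit}
Let $A$ be a stable Yang-Mills connection over $\RR^4$ with $0<\sup|F|<\infty$. Then some sequence of translates and dilates of $A$ converges in $C^\infty_{\mathrm{loc}}$, modulo gauge transformations, to a non-flat Yang-Mills connection over $\RR^4$ with bounded curvature for which $[f_j^+,f^-]=0$ for all $j$.
\end{lem}

\begin{proof}
Put $S_\alpha=\sum_je_je_\alpha[f_j^+,f^-]$. In this proof $C$ denotes universal constants.

\setcounter{step}{0}
\begin{step}[A weak bound for $S_\alpha$]
Let $\varphi$ be a cutoff function equal to $1$ on $B_{3R}$ and supported in $B_{4R}$, with $|d\varphi|\leq2/R$. By stability, Lemma \ref{lem:average}, and \eqref{eq:YM},
\[
0\leq Q(e_\alpha\varphi f^-)\leq CR^{-2}\int_{B_{4R}}|F|^2 .
\]
If $b$ is supported in $B_{3R}$, then $Q(e_\alpha\varphi f^-,b)=\int\langle S_\alpha,b\rangle$ by \eqref{eq:Qplus}. Put $W(R)=\int_{B_R}|F|^3$. The Cauchy-Schwarz and H\"older inequalities give
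\begin{equation}
\label{eq:weak}
\Big|\int\langle S_\alpha,b\rangle\Big|\leq CR^{-1/3}W(4R)^{1/3}Q(b)^{1/2}.
\end{equation}
The function $W$ is non-decreasing, eventually positive, and $O(R^4)$. Hence there are arbitrarily large $R$ with $W(4R)\leq4^5W(R)$. We consider only such $R$.
\end{step}

\begin{step}[Selection of peaks]
Fix $\Lambda\geq4$ and put $\rho=|F|^{-1/2}$, a continuous function with values in $(0,\infty]$ and a positive lower bound. Call $y$ a \emph{peak} if $\rho(y)<\infty$ and
\begin{equation}
\label{eq:peak}
\rho(z)\geq\rho(y)-|z-y|/\Lambda\quad\text{for all }z\in\RR^4 .
\end{equation}
The set $Y$ of peaks with $|y|\leq2R$ and $\rho(y)\leq R/\Lambda$ is compact. Choose $y_1,y_2,\ldots\in Y$ successively, each minimizing $\rho$ among the points $y\in Y$ for which the open ball $B_{\rho(y)}(y)$ misses the balls already chosen. The process stops after finitely many steps. Write $\rho_m=\rho(y_m)$ and $Z=\sum\rho_m^{-2}$. For each $y\in Y$ there is an $m$ with $\rho_m\leq\rho(y)$ and $|y-y_m|\leq2\rho(y)$.

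Let $x\in B_R$ satisfy $\rho(x)\leq R/\Lambda$, and let $y$ minimize $\rho(y)+|x-y|/\Lambda$ over $\RR^4$. The minimum is at most $\rho(x)$, and $y$ is a peak by the triangle inequality. Hence $y\in Y$, and for some $m$,
\[
\rho_m+|x-y_m|/\Lambda\leq2\rho(x).
\]
At the other points of $B_R$ we have $|F|^3\leq(\Lambda/R)^6$. Therefore
\[
W(R)\leq64\sum_m\int_{\RR^4}\Big(\rho_m+\frac{|x-y_m|}{\Lambda}\Big)^{-6}dx+C\Lambda^6R^{-2}
\leq C\Lambda^4Z+C\Lambda^6R^{-2}.
\]
For large $R$ the last term can be absorbed, and so
\begin{equation}
\label{eq:WZ}
W(R)\leq C\Lambda^4Z .
\end{equation}
\end{step}

\begin{step}[A peak at which $S_\alpha$ is small]
Fix $\beta\in C_c^\infty(B_1;\RR)$ with $\beta(0)=1$, and set
\[
\beta_m(x)=\beta\Big(\frac{x-y_m}{\rho_m}\Big),\qquad
\sigma_m=\rho_m^4\sum_\alpha\int\beta_m^2|S_\alpha|^2,\qquad
b_\alpha=\sum_m\rho_m^2\beta_m^2S_\alpha .
\]
The number $\sigma_m$ is scale invariant and $b_\alpha$ is supported in $B_{3R}$. By \eqref{eq:peak}, $|F|\leq4\rho_m^{-2}$ on $B_{2\rho_m}(y_m)$. Thus $|b_\alpha|\leq C\rho_m^{-2}$ and $|\nabla b_\alpha|\leq C\rho_m^{-3}$ on $B_{\rho_m}(y_m)$, which gives $Q(b_\alpha)\leq CZ$. From \eqref{eq:weak},
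\[
Z\min_m\sigma_m\leq\sum_m\rho_m^{-2}\sigma_m=\sum_\alpha\int\langle S_\alpha,b_\alpha\rangle\leq CR^{-1/3}W(R)^{1/3}Z^{1/2}.
\]
With \eqref{eq:WZ}, this gives $\min\sigma_m\leq C\Lambda^2R^{-1/3}W(R)^{-1/6}$, which tends to zero as $R\to\infty$.
\end{step}

So for every $\Lambda\geq4$ there is a peak with $\sigma_m\leq1/\Lambda$. Translate it to the origin, dilate so that $\rho_m=1$, and let $\Lambda\to\infty$. By \eqref{eq:peak}, a subsequence converges to a Yang-Mills connection with $|F|\leq1=|F(0)|$. Its fields $S_\alpha$ vanish near the origin, and hence everywhere by analyticity. The conclusion follows from \eqref{eq:indep}.
\end{proof}

\subsection{The Liouville theorem}

\begin{thm}[Entire tame connections with bounded curvature]
\label{thm:liouville}
Let $A$ be a tame Yang-Mills connection over $\RR^4$ with bounded curvature and $N(A)<\infty$. Then $A$ is flat.
\end{thm}

\begin{proof}
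Suppose not. The hypotheses pass to the limit in Lemma \ref{lem:limit}, so we may assume that $[f_j^+,f^-]=0$ for all $j$.

First suppose that neither $F^+$ nor $F^-$ vanishes identically. Lemma \ref{lem:reducible}, with $\psi=f^-$, provides a non-zero parallel section $\xi$. Then $[F,\xi]=0$, so $F$ is $\xi$ times a bounded harmonic two-form, which is constant. Scale $\xi$ so that $\ad\xi$ acts on $\xi^\perp\cong\CC$ as $\sqrt{-1}$. In suitable Euclidean coordinates,
\[
F=(b_1\,dx_0\wedge dx_1+b_2\,dx_2\wedge dx_3)\,\xi,\qquad b_1>|b_2|,
\]
the inequality being strict because $F^+$ and $F^-$ are both non-zero. This field has the Nielsen-Olesen instability \cite{NO}. Indeed, the Weitzenb\"ock formula reads
\[
Q(a)+\|d_A^*a\|^2=\|\nabla a\|^2+2\sum_{\mu,\nu}\int\langle[F_{\mu\nu},a_\mu],a_\nu\rangle .
\]
For a compactly supported section $s$ of $\xi^\perp$ and $a=s\,dx_0-\sqrt{-1}\,s\,dx_1$, it gives $Q(a)\leq2\|\nabla s\|^2-4b_1\|s\|^2$. The infimum of $\|\nabla s\|^2/\|s\|^2$ is the lowest Landau level, $b_1+|b_2|$, which is less than $2b_1$. This contradicts stability.

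Hence $A$ is an instanton, and after a reflection we may assume that $F^+=0$. Let $\beta_R$ be as in the proof of Lemma \ref{lem:range}. If the energy were finite, then \eqref{eq:hardy} with $\varphi=\beta_R$ and $x_0=0$ would give $F=0$ as $R\to\infty$. So the energy is infinite. By Proposition \ref{prop:kernel}, the $L^2$ kernel of $D^+$ is infinite-dimensional. For $\psi$ in this kernel,
\[
2R\|D^+(\beta_R\psi)\|\leq4\|\psi\|_{L^2(\RR^4\setminus B_R)}\longrightarrow0,\qquad\|\beta_R\psi\|\longrightarrow\|\psi\|,
\]
uniformly on the unit sphere of any finite-dimensional subspace. Thus $N(A)=\infty$, a contradiction.
\end{proof}

\subsection{Curvature and energy estimates}

\begin{cor}[Interior curvature estimate]
\label{cor:curvature}
There is a non-decreasing function $\Gamma$ such that every Yang-Mills connection that is tame on a ball $B_r(x)$, and has $N(A)\leq n$, obeys $|F(x)|\leq\Gamma(n)r^{-2}$.
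\end{cor}

\begin{proof}
Otherwise, for some $n$, there are tame connections $A_i$ on $B_2$ with $N(A_i)\leq n$ and $|F_{A_i}(0)|\to\infty$. Let $y_i$ maximize $(1-|y|)^2|F_{A_i}(y)|$ on the closed unit ball. Translate $y_i$ to the origin and dilate so that the curvature there has norm one. The new connections have $|F|\leq4$ on balls whose radii tend to infinity. A subsequence converges to a non-flat, tame connection over $\RR^4$ with bounded curvature and $N\leq n$. This contradicts Theorem \ref{thm:liouville}.
\end{proof}

For $0\leq r<R<\infty$ and an annulus $U=\{r\leq|x-x_0|<R\}$, we write $2U=\{r/2\leq|x-x_0|<2R\}$. The next bound does not depend on the ratio $R/r$.

\begin{cor}[Energy estimate on annuli]
\label{cor:annulus}
If a Yang-Mills connection with $N(A)\leq n$ is tame on the interior of $2U$, then $\int_U|F|^2\leq C\,\Gamma(n)^2$ for a universal constant $C$.
\end{cor}

\begin{proof}
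Choose $\varphi$ equal to $1$ on $U$ and supported where $2r/3\leq|x-x_0|\leq3R/2$, with $|x-x_0|\,|d\varphi|\leq C$. Then $d\varphi$ is supported in two shells, each with ratio of radii at most $3/2$; the inner shell is absent if $r=0$. For $x$ in these shells, the ball about $x$ of radius $|x-x_0|/4$ lies in the interior of $2U$. By Corollary \ref{cor:curvature}, $|F(x)|\leq16\Gamma(n)|x-x_0|^{-2}$ there. Now apply \eqref{eq:hardy}.
\end{proof}

\section{Completion of the proofs of the main results}
\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:bernstein}]
Instantons are stable by \eqref{eq:Qplus} and \eqref{eq:Qminus}. Suppose that $A$ is stable and non-minimal. Propositions \ref{prop:N} and \ref{prop:tame}, with $I=0$, show that $N(A)=0$ and that $A$ is tame on $\RR^4$. Letting $r\to\infty$ in Corollary \ref{cor:curvature} gives $F=0$, contradicting non-minimality.
\end{proof}

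For Theorem \ref{thm:energy} we need the following special case of a result of Grigor'yan, Netrusov, and Yau.

\begin{thm}[Decomposition of a measure by annuli]
\label{thm:GNY}
(See \cite[Theorem 1.1]{GNY}.)
There is a constant $c>0$ such that, for every finite, non-atomic Radon measure $\nu$ on $\RR^4$ and every integer $k\geq1$, there are annuli $U_1,\ldots,U_k$ with $\nu(U_i)\geq c\,\nu(\RR^4)/k$ for which $2U_1,\ldots,2U_k$ are disjoint.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:energy}]
Let $A$ be non-minimal with $I=\Ind A<\infty$, and let $T>0$. Apply Theorem \ref{thm:GNY} to the restriction of $|F|^2dx$ to $B_T$, with $k=33I+1$. By Proposition \ref{prop:tame}, $A$ is tame on the interior of at least one $2U_i$. By Proposition \ref{prop:N} and Corollary \ref{cor:annulus},
\[
\int_{B_T}|F|^2\leq\frac kc\int_{U_i}|F|^2\leq\frac Cc\,(33I+1)\,\Gamma(20I)^2 .
\]
The right-hand side is independent of $T$, and we take it as $\Theta(I)$.

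A Yang-Mills connection over $\RR^4$ with finite energy extends to $S^4$ by \cite{UhlRem}. Conversely, a Yang-Mills connection over $S^4$ has finite index, by ellipticity of the Hessian modulo gauge transformations. By conformal invariance, its restriction to $\RR^4$ has no larger index. This proves the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sphere}]
Restriction to $\RR^4$ preserves the energy and non-minimality, and does not increase the index. So the first assertion follows from Theorem \ref{thm:energy}. The second follows from the first and from the upper bound for the index in terms of the energy proved in \cite{GKSindex}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:closed}]
Otherwise there are stable Yang-Mills connections $A_i$ and points $x_i$ with $|F_{A_i}^\pm(x_i)|>\eps m_i+i$ for both signs, where $m_i=\|F_{A_i}\|_{L^\infty}$. In particular $m_i\to\infty$. With respect to the metrics $m_ig$, the curvatures are bounded by one. In normal coordinates at $x_i$, a subsequence converges to a stable Yang-Mills connection over $\RR^4$ with $|F^\pm(0)|\geq\eps$ for both signs. This contradicts Theorem \ref{thm:bernstein}.
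\end{proof}

\appendix

\section{Harmonic spinors for instantons of infinite energy}
\label{app}
The computation below is a local form of the index theorem. It rests on the expression of the spinor propagator in a self-dual field through the scalar one, as in Brown, Carlitz, Creamer, and Lee \cite{BCCL}.

\begin{prop}[Infinite energy gives infinitely many harmonic spinors]
\label{prop:kernel}
Let $A$ be a connection over $\RR^4$ with $F^+=0$, bounded curvature, and infinite energy. Then the $L^2$ kernel of $D^+$ is infinite-dimensional.
\end{prop}

\begin{proof}
Write $D=D^+$, so that $D^*\phi=-\sum(\nabla_\mu\phi)e_\mu$. Since $F^+=0$,
\[
DD^*=\nabla^*\nabla,\qquad D^*D=\nabla^*\nabla+V,\qquad V\psi=\sum_j[f_j^-,\psi]e_j .
\]
Here $\tr V=0$ and $\tr V^2=4|f^-|^2=8|F|^2$. These operators are essentially self-adjoint because $\RR^4$ is complete. Let $K_t(x,y)$ be the heat kernel of $\nabla^*\nabla$ on $\fg$-valued functions, and set
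\[
k_t(x)=\tr K_t(x,x),\qquad h_t(x)=\tr e^{-tD^*D}(x,x).
\]
Kato's inequality \cite{HSU} gives $0\leq k_t\leq k_t^0:=3(4\pi t)^{-2}$. Put
\[
u(x)=\int_0^\infty\big(k_t^0-k_t(x)\big)\,dt\geq0 .
\]

\setcounter{step}{0}
\begin{step}[A bound for $u$]
There are universal constants $\eps_0$ and $C$ such that
\begin{equation}
\label{eq:ubound}
\int_{B_r(x)}|F|^2\leq\eps_0\quad\Longrightarrow\quad u(x)\leq Cr^{-2}.
\end{equation}
To see this, scale so that $r=1$. The integral over $t\geq1$ is bounded by that of $k_t^0$. By Uhlenbeck's small-energy regularity, there is a gauge on $B_{1/2}(x)$ in which $A$ and all its derivatives have universal bounds. By finite propagation speed \cite{CGT}, cutting off $A$ outside $B_{1/4}(x)$ in this gauge changes $k_t(x)$ by a universally bounded amount for $t\leq1$. The heat expansion of a connection Laplacian on flat space has no term of order $t^{-1}$ \cite{Gilkey}. Hence $k_t^0-k_t(x)\leq C$ for $t\leq1$, which proves \eqref{eq:ubound}.

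Put $E(R)=\int_{B_R}|F|^2$. For $s\leq R$, Fubini's theorem shows that the set of $x\in B_{2R}$ with $\int_{B_s(x)}|F|^2>\eps_0$ has measure at most $Cs^4E(3R)$. By \eqref{eq:ubound}, the set $\{u>\lambda\}\cap B_{2R}$ has measure at most $C\lambda^{-2}E(3R)$ whenever $\lambda\geq CR^{-2}$. Integrating in $\lambda$, and splitting the integral at $\lambda=CR^{-2}(1+E(3R))^{1/2}$, gives
\begin{equation}
\label{eq:uint}
\int_{B_{2R}}u\leq CR^2\big(1+E(3R)\big)^{1/2}.
\end{equation}
\end{step}

\begin{step}[The local index identity]
We have $\partial_te^{-tD^*D}=-D^*e^{-t\nabla^*\nabla}D$. Right multiplication by $\bar e_\nu e_\mu$ on $\HH$ has trace $4\delta_{\mu\nu}$, so
\[
\partial_th_t=-4g_t,\qquad g_t(x):=\sum_\mu\tr\nabla_\mu^x\nabla_\mu^yK_t(x,y)\big|_{y=x}.
\]
The heat equation in each variable gives $\sum\partial_\mu^2k_t=2\partial_tk_t+2g_t$. Therefore
\[
\partial_t(h_t-4k_t)=2\sum_\mu\partial_\mu^2(k_t^0-k_t).
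\]
As $t\to0$, the heat expansion \cite{Gilkey} shows that, locally uniformly,
\[
h_t-4k_t\longrightarrow\frac{\tr V^2}{2(4\pi)^2}=\frac{|F|^2}{4\pi^2}.
\]
As $t\to\infty$, we have $k_t\to0$, while $h_t$ decreases to $h_\infty=\sum|\psi_i|^2$, where $(\psi_i)$ is an orthonormal basis of the $L^2$ kernel of $D$. Thus, for $\varphi\in C_c^\infty(\RR^4;\RR)$,
\begin{equation}
\label{eq:localindex}
\int\varphi\,h_\infty=\frac1{4\pi^2}\int\varphi|F|^2+2\int u\sum_\mu\partial_\mu^2\varphi .
\end{equation}
\end{step}

Take $0\leq\varphi\leq1$ equal to $1$ on $B_R$ and supported in $B_{2R}$, with second derivatives bounded by $CR^{-2}$. By \eqref{eq:uint} and \eqref{eq:localindex},
\[
\dim\ker_{L^2}D\geq\frac{E(R)}{4\pi^2}-C\big(1+E(3R)\big)^{1/2}.
\]
Since $E(R)=O(R^4)$, there are arbitrarily large $R$ with $E(3R)\leq3^5E(R)$. Since $E(R)\to\infty$, the right-hand side tends to infinity along these radii.
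\end{proof}

\begin{thebibliography}{99}

\bibitem{BL}
J.-P. Bourguignon and H.~B. Lawson, Jr., \emph{Stability and isolation phenomena for Yang-Mills fields}, Comm. Math. Phys. \textbf{79} (1981), 189--230.

\bibitem{BLS}
J.-P. Bourguignon, H.~B. Lawson, Jr., and J.~Simons, \emph{Stability and gap phenomena for Yang-Mills fields}, Proc. Nat. Acad. Sci. U.S.A. \textbf{76} (1979), 1550--1553.

\bibitem{BCCL}
L.~S. Brown, R.~D. Carlitz, D.~B. Creamer, and C.~Lee, \emph{Propagation functions in pseudoparticle fields}, Phys. Rev. D \textbf{17} (1978), 1583--1597.

\bibitem{CGT}
J.~Cheeger, M.~Gromov, and M.~Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. \textbf{17} (1982), 15--53.

\bibitem{dCP}
M.~do Carmo and C.~K. Peng, \emph{Stable complete minimal surfaces in $\RR^3$ are planes}, Bull. Amer. Math. Soc. (N.S.) \textbf{1} (1979), 903--906.

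\bibitem{DK}
S.~K. Donaldson and P.~B. Kronheimer, \emph{The geometry of four-manifolds}, Oxford University Press, New York, 1990.

\bibitem{Feehan}
P.~M.~N. Feehan, \emph{Energy gap for Yang-Mills connections, I: Four-dimensional closed Riemannian manifolds}, Adv. Math. \textbf{296} (2016), 55--84.

\bibitem{FC}
D.~Fischer-Colbrie, \emph{On complete minimal surfaces with finite Morse index in three-manifolds}, Invent. Math. \textbf{82} (1985), 121--132.

\bibitem{FCS}
D.~Fischer-Colbrie and R.~Schoen, \emph{The structure of complete stable minimal surfaces in $3$-manifolds of non-negative scalar curvature}, Comm. Pure Appl. Math. \textbf{33} (1980), 199--211.

\bibitem{GeXiao}
J.~Ge and L.~Xiao, \emph{Weakly stable irreducible Yang-Mills fields over $S^4$}, arXiv:2603.17352.

\bibitem{Gilkey}
P.~B. Gilkey, \emph{Invariance theory, the heat equation, and the Atiyah-Singer index theorem}, second ed., CRC Press, Boca Raton, FL, 1995.

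\bibitem{GNY}
A.~Grigor'yan, Y.~Netrusov, and S.-T. Yau, \emph{Eigenvalues of elliptic operators and geometric applications}, Surveys in Differential Geometry, vol.~IX, International Press, Somerville, MA, 2004, pp.~147--217.

\bibitem{GKSgap}
M.~Gursky, C.~L. Kelleher, and J.~Streets, \emph{A conformally invariant gap theorem in Yang-Mills theory}, Comm. Math. Phys. \textbf{361} (2018), 1155--1167.

\bibitem{GKSindex}
M.~Gursky, C.~L. Kelleher, and J.~Streets, \emph{Index-energy estimates for Yang-Mills connections and Einstein metrics}, Comm. Math. Phys. \textbf{376} (2020), 117--143.

\bibitem{HSU}
H.~Hess, R.~Schrader, and D.~A. Uhlenbrock, \emph{Domination of semigroups and generalization of Kato's inequality}, Duke Math. J. \textbf{44} (1977), 893--904.

\bibitem{Micallef}
M.~J. Micallef, \emph{Stable minimal surfaces in Euclidean space}, J. Differential Geom. \textbf{19} (1984), 57--84.

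\bibitem{MinOo}
M.~Min-Oo, \emph{An $L_2$-isolation theorem for Yang-Mills fields}, Compositio Math. \textbf{47} (1982), 153--163.

\bibitem{NO}
N.~K. Nielsen and P.~Olesen, \emph{An unstable Yang-Mills field mode}, Nuclear Phys. B \textbf{144} (1978), 376--396.

\bibitem{Parker}
T.~H. Parker, \emph{Gauge theories on four-dimensional Riemannian manifolds}, Comm. Math. Phys. \textbf{85} (1982), 563--602.

\bibitem{SadunSegert}
L.~Sadun and J.~Segert, \emph{Non-self-dual Yang-Mills connections with quadrupole symmetry}, Comm. Math. Phys. \textbf{145} (1992), 363--391.

\bibitem{SSY}
R.~Schoen, L.~Simon, and S.-T. Yau, \emph{Curvature estimates for minimal hypersurfaces}, Acta Math. \textbf{134} (1975), 275--288.

\bibitem{SSU}
L.~M. Sibner, R.~J. Sibner, and K.~K. Uhlenbeck, \emph{Solutions to Yang-Mills equations that are not self-dual}, Proc. Nat. Acad. Sci. U.S.A. \textbf{86} (1989), 8610--8613.

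\bibitem{Stern}
M.~Stern, \emph{Geometry of minimal energy Yang-Mills connections}, J. Differential Geom. \textbf{86} (2010), 163--188.

\bibitem{TauStab}
C.~H. Taubes, \emph{Stability in Yang-Mills theories}, Comm. Math. Phys. \textbf{91} (1983), 235--263.

\bibitem{TauFrame}
C.~H. Taubes, \emph{A framework for Morse theory for the Yang-Mills functional}, Invent. Math. \textbf{94} (1988), 327--402.

\bibitem{UhlLp}
K.~K. Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. \textbf{83} (1982), 31--42.

\bibitem{UhlRem}
K.~K. Uhlenbeck, \emph{Removable singularities in Yang-Mills fields}, Comm. Math. Phys. \textbf{83} (1982), 11--29.

\end{thebibliography}

\end{document}
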